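# Asymptotic stability in the energy space of the Bloch walls of the MSTB model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Montonen–Sarker–Trullinger–Bishop model is a system of two wave equations on the line with an anisotropy parameter $\sigma$. For $0<\sigma<1$ its stable kinks are the Bloch walls. We prove that, for all $\sigma$ outside a closed countable set, Bloch walls of any speed are asymptotically stable under arbitrary small perturbations of finite energy. No spectral or Fermi golden rule hypothesis is made.

## §1 Introduction

We study the system
$$u_{tt}-u_{xx}+F(u)=0,\qquad u:\mathbb R\times\mathbb R\to\mathbb R^2, \tag{1.1}$$
where
$$F=\nabla W,\qquad W(u)=\frac{(|u|^2-1)^2}{2\sigma^2}+\frac{u_2^2}{2},\qquad 0<\sigma<1 .$$
Up to a dilation of $(t,x)$, this is the model of Montonen [Mo] and of Sarker, Trullinger & Bishop [STB]. Its static energy is that of the anisotropic XY model. The vacua $(\pm1,0)$ are joined by the Bloch wall
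$$B(x)=(\tanh x,\ \beta\operatorname{sech}x),\qquad \beta=\sqrt{1-\sigma^2},$$
and by its reflection in $u_2$. For $|v|<1$ and $\gamma=(1-v^2)^{-1/2}$, the moving wall $B(\gamma(x-vt))$ has Cauchy data $\mathbf B_v=(B(\gamma x),-\gamma vB'(\gamma x))$.

**Theorem 1.1.** *There is a countable set $\Sigma$, closed in $(0,1)$, with the following property. Let $\sigma\notin\Sigma$ and $|v_0|<1$. There exist $\delta_0,C>0$ such that, if*
$$\|(u,u_t)(0)-\mathbf B_{v_0}\|_{H^1\times L^2}\le\delta\le\delta_0,$$
*then the solution of (1.1) is global, and there are $v_+$ with $|v_+-v_0|\le C\delta$ and $y\in C^1([0,\infty))$ with $\dot y(t)\to v_+$ such that, for every bounded interval $I$,*
$$\lim_{t\to\infty}\|(u,u_t)(t,\cdot+y(t))-\mathbf B_{v_+}\|_{H^1(I)\times L^2(I)}=0 .$$

The energetic stability of Bloch walls has been discussed since [STB], and [WB] proves that they are the only energy minimizing kinks. Their dynamics has been studied numerically, see [A]. We know of no earlier result on their asymptotic stability.

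For a single real field much more is known. Kowalczyk, Martel & Muñoz [KMM1] proved asymptotic stability of the $\phi^4$ kink under odd perturbations. Odd perturbations of more general kinks with internal modes are treated in [KM, CM1], under spectral hypotheses and under the nonlinear Fermi golden rule (FGR) of [Si, SW]. Moving kinks are treated in [KMMV] when there is no internal mode, and in [CLY] when there is one.

Three difficulties separate (1.1) from these results.

- The linearized operator is a coupled matrix operator with two thresholds, so it could have embedded eigenvalues or an embedded resonance.
- Its internal mode is not explicit. In [A] it is found numerically for $\sigma$ large enough. We show that there is exactly one for every $\sigma$.
- The frequency of this mode tends to $0$ as $\sigma\to1$, so the FGR is needed at every order $N\ge2$.

To prove the FGR of order $N$, we continue its coefficient analytically in $\sigma$ into the range where the $N$-th harmonic does not radiate, up to $\sigma=1$. There it reduces to a Taylor coefficient of the separatrix of a Duffing oscillator. Analyticity in a parameter was used in [CM2] for rules of order three and four.

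The set $\Sigma$ consists of the values where a harmonic of the internal mode falls on the lower threshold, or where the relevant FGR coefficient vanishes. We prove nothing for $\sigma\in\Sigma$.

The nonlinear argument combines a virial inequality in the manner of [KMM2, KMMV] with Kato smoothing. This combination is due to Cuccagna & Maeda, see [CM2, CDM]. The use of smoothing in the energy space in one dimension goes back to Mizumachi [Mi] and, with an internal mode of arbitrarily small frequency, to Cuccagna [C]. We also use a refined profile as in [CM1], and an FGR functional modelled on that of [KM].

In what follows $\theta=\tanh x$ and $s=\operatorname{sech}x$. The pairing $\langle f,g\rangle=\int f\cdot g\,dx$ is bilinear, and
$$\Omega((f,g),(\tilde f,\tilde g))=\langle f,\tilde g\rangle-\langle g,\tilde f\rangle .$$
A function $w=(w_1,w_2)$ is *symmetric* if $w_1$ is odd and $w_2$ is even, and *antisymmetric* if the parities are reversed. Thus $B$ is symmetric, and $F$ preserves symmetric functions.

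## §2 Linearization, Fermi golden rule and orbital stability

Set $m=2/\sigma>2$, $n=m\beta=\sqrt{m^2-4}$ and $P=-\partial_x^2-2s^2$. The linearized operator is
$$L=-\partial_x^2+F'(B)=\begin{pmatrix}P+m^2\theta^2&mn\,\theta s\\ mn\,\theta s&P+1+n^2s^2\end{pmatrix}. \tag{2.1}$$
It preserves the two parity classes, and $L=-\partial_x^2+\operatorname{diag}(m^2,1)+V$ with $|V|\lesssim e^{-|x|}$.

If $Lw=Ew$ with $E$ real and $w'\in L^2$, then $w'$ decays exponentially. So does $w$, except that $w_1$ (if $E=m^2$) or $w_2$ (if $E=1$) may have nonzero limits. Such solutions are therefore the eigenfunctions and the threshold resonances. The next statement is proved in Appendix A.

**Proposition 2.1.** *For every $m>2$ there are $\lambda\in(0,1)$ and a real symmetric eigenfunction $\xi$, with $L\xi=\lambda^2\xi$, such that:*

(a) *the only solutions of $Lw=Ew$ with $E\in\mathbb R$ and $w'\in L^2$ are the multiples of $B'$, with $E=0$, and the multiples of $\xi$;*

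(b) *$\lambda$ is analytic in $m$, $\lambda^2\le 2n^2/3$, and $d\lambda/dm>0$ wherever $\lambda^2<1/3$.*

Put $a_1=\xi$. For $k\ge2$ with $(k-1)\lambda<1$, define recursively
$$G_k=-\Big(\text{coefficient of }z^k\text{ in }F\big(B+\textstyle\sum_{j<k}z^ja_j\big)\Big),\qquad a_k=(L-k^2\lambda^2)^{-1}G_k\ \text{ if }k\lambda<1 . \tag{2.2}$$
These functions are real, symmetric, smooth and exponentially decaying. The FGR is the following statement, proved in Appendix B.

**Proposition 2.2.** *There is a countable set $\Sigma$, closed in $(0,1)$, such that for $\sigma\notin\Sigma$ there are an integer $N\ge2$ with $(N-1)\lambda<1<N\lambda$ and a bounded real solution of $L\Psi=N^2\lambda^2\Psi$ with*
$$\Gamma:=\langle G_N,\Psi\rangle\ne0 .$$

Write (1.1) as $U_t=\mathcal F(U)$, with $U=(u,u_t)$. This equation is locally well posed in $\mathbf B_{v_0}+H^1\times L^2$, and it conserves
$$\mathcal E(U)=\int\tfrac12|u_t|^2+\tfrac12|u_x|^2+W(u),\qquad \mathcal P(U)=\langle u_t,u_x\rangle .$$
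We write $\gamma_0=(1-v_0^2)^{-1/2}$.

**Lemma 2.3.** *For small $\delta$ the solution in Theorem 1.1 is global, and $\inf_y\|U(t,\cdot+y)-\mathbf B_{v_0}\|_{H^1\times L^2}\lesssim\delta$ for all $t$.*

*Proof.* Let $R=(f,g)$ be small and $f(x)=w(\gamma_0x)$. Then
$$(\mathcal E+v_0\mathcal P)(\mathbf B_{v_0}+R)-(\mathcal E+v_0\mathcal P)(\mathbf B_{v_0})=\tfrac12\|g+v_0f_x\|_{L^2}^2+\tfrac1{2\gamma_0}\langle Lw,w\rangle+O(\|f\|_{H^1}^3).$$
A translation achieves $\langle w,B'\rangle=0$. The quadratic part is then coercive by Proposition 2.1. The conservation laws and a continuity argument give the claim. ∎

## §3 Kato smoothing for the moving wall

In this section $v=v_0$ and $\gamma=\gamma_0$. In the frame of the wall, the linearized flow is generated by
$$\mathcal L(f,g)=\big(g+vf_x,\ f_{xx}+vg_x-F'(B(\gamma x))f\big),$$
which is skew for $\Omega$. If $L\psi=\omega^2\psi$, the Cauchy data of the boosted wave $e^{i\omega\gamma(t-vx)}\psi(\gamma(x-vt))$ are
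$$[\psi]_\omega=e^{-i\omega\gamma vx}\big(\psi(\gamma x),\ i\omega\gamma\psi(\gamma x)-\gamma v\psi'(\gamma x)\big),\qquad \mathcal L[\psi]_\omega=i\omega\gamma^{-1}[\psi]_\omega .$$

Let $\mathcal T$ be the complex span of $\partial_x\mathbf B_v$, $\partial_v\mathbf B_v$ and $[\xi]_{\pm\lambda}$. We have $\mathcal L\partial_x\mathbf B_v=0$ and $\mathcal L\partial_v\mathbf B_v=-\partial_x\mathbf B_v$. So $\mathcal T$ is invariant, with eigenvalues $0,\pm i\lambda/\gamma$. The first two generators are $\Omega$-orthogonal to the last two, and
$$\Omega(\partial_x\mathbf B_v,\partial_v\mathbf B_v)=-\gamma^3\|B'\|_{L^2}^2,\qquad \Omega([\xi]_\lambda,[\xi]_{-\lambda})=-2i\lambda\|\xi\|_{L^2}^2 .$$
Hence $\Omega$ is nondegenerate on $\mathcal T$.

Let $\Pi R\in\mathbb C^4$ be the vector of the $\Omega$-products of $R$ with the four generators. For a fixed $\kappa\in(0,1]$ put
$$\|f\|_{loc}^2=|f(0)|^2+\int e^{-\kappa|x|}|f|^2 .$$

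**Lemma 3.1.** *Let $\tau\in\mathbb R$. Let $R=(f,g)\in H^1\times L^2$ and $k_1,k_2,k_3\in L^2$ have compact support and satisfy $(i\tau-\mathcal L)R=(k_1,k_2+k_3')$. Then*
$$\|f\|_{loc}\lesssim K+|\Pi R|,\qquad K=\textstyle\sum_j\|k_j\|_{L^1},$$
*with a constant independent of $\tau$ and of the supports.*

*Proof.* Eliminate $g=(i\tau-v\partial_x)f-k_1$. Set $\omega=\gamma\tau$ and $f(x)=e^{-i\omega\gamma vx}w(\gamma x)$. Then
$$(L-\omega^2)w=l_1+l_2',\qquad \|l_1\|_{L^1}\lesssim(1+|\omega|)K,\quad \|l_2\|_{L^1}\lesssim K .$$
Let $\mu=\operatorname{diag}(\sqrt{m^2-\omega^2},\sqrt{1-\omega^2})$, with entries in $[0,\infty)\cup i[0,\infty)$. Put $q=w'+l_2$ and $h=l_1-Vw$. Then $q'=\mu^2w-h$, and compactness of the supports gives
$$\begin{aligned}(q+\mu w)(x)&=\int_x^\infty e^{-\mu(y-x)}(h+\mu l_2)\,dy,\\ (q-\mu w)(x)&=-\int_{-\infty}^xe^{-\mu(x-y)}(h-\mu l_2)\,dy .\end{aligned} \tag{3.1}$$
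These formulas remain true if the sign of an imaginary entry of $\mu$ is changed. We also have $\int_{|y|>r}|Vw|\lesssim e^{-r/2}\|f\|_{loc}$.

For large $|\omega|$, (3.1) gives $\|w\|_{L^\infty}\lesssim K+|\omega|^{-1}\|f\|_{loc}$, which proves the estimate.

Suppose that the estimate fails for bounded $\omega$. There is then a sequence with $\omega_j\to\omega$, $\|f_j\|_{loc}=1$ and $K_j+|\Pi R_j|\to0$. By (3.1), $q_j$ is bounded in $L^\infty$. Moreover $w_j(x)=w_j(0)+\int_0^xq_j+o(1)$ uniformly. So $|w_j|\lesssim1+|x|$, and a subsequence converges locally uniformly to a nonzero solution of $Lw=\omega^2w$.

Passing to the limit in (3.1), we get $w'\pm\mu w=O(e^{-|x|/2})$ for $\pm x>0$. In a component where $\mu$ is imaginary, both signs are allowed on both half-lines. In every case $w'\in L^2$, so $[w]_\omega\in\mathcal T$ by Proposition 2.1(a). But $\Pi[w]_\omega=\lim\Pi R_j=0$. Hence $w=0$, a contradiction. ∎

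**Lemma 3.2.** *Let $A\ge1$. Let $R=(f,g)\in C([0,T];H^1\times L^2)$ and $K_1,K_2,K_3\in L^2([0,T]\times\mathbb R)$ be supported in $|x|\le2A$ and satisfy $R_t=\mathcal LR+(K_1,K_2+\partial_xK_3)$. Then, uniformly in $A$ and $T$,*
$$\big\|\,\|f\|_{loc}\big\|_{L^2_t}\lesssim\sum_j\|K_j\|_{L^1_xL^2_t}+\|\Pi R\|_{L^2_t}+A^{1/2}\sup_t\|R\|_{H^1\times L^2}.$$

*Proof.* We may assume $T>2$. Multiply $R$ by $\min(1,t,T-t)$ and extend by zero. The last term in the estimate controls the new source, and also $f$ on $[0,1]\cup[T-1,T]$. Take the Fourier transform in $t$ and apply Lemma 3.1. Conclude by Plancherel's theorem and Minkowski's inequality $\|\hat K\|_{L^2_\tau L^1_x}\le\|\hat K\|_{L^1_xL^2_\tau}$. ∎

## §4 Proof of Theorem 1.1

Fix $\sigma\notin\Sigma$, and take $N,\Psi,\Gamma$ from Proposition 2.2. In §4.1 we construct a smooth family of Cauchy data $\Phi_p$, indexed by $p=(y,v,z)$ with $z\in\mathbb C$, such that $\Phi_{(y,v,0)}=\mathbf B_v(\cdot-y)$. Theorem 1.1 follows from the next statement.

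**Theorem 4.1.** *In the setting of Theorem 1.1 we have $U(t)=\Phi_{p(t)}+R(t,\cdot-y(t))$, with $p\in C^1$ and $R=(f,g)$, and for some $\kappa>0$*
$$\int_0^\infty\Big(|z|^{2N}+\|e^{-\kappa|x|/2}(f,f_x,g)\|_{L^2}^2\Big)dt\le C\delta^2 .$$
*The integrand tends to $0$ as $t\to\infty$. The functions $v$ and $\dot y$ have a common limit $v_+$, and $|v_+-v_0|\le C\delta$.*

### §4.1 Refined profile and modulation

**Lemma 4.2.** *There are a real polynomial $\Lambda=\lambda+\sum_{k\ge1}\Lambda_k|z|^{2k}$ and real, symmetric, smooth, exponentially decaying functions $\phi_{jk}=\phi_{kj}$, with $\phi_{10}=\xi$, such that*
$$\phi[z]=B+\sum_{1\le j+k\le N}z^j\bar z^k\phi_{jk}$$
*satisfies, with $\vartheta=\arg z$,*
$$\Lambda^2\partial_\vartheta^2\phi-\phi_{xx}+F(\phi)=-(z^N+\bar z^N)G_N+O(|z|^{N+1}).$$
*The remainder is a polynomial in $z,\bar z$ with smooth, exponentially decaying coefficients.*

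*Proof.* We use induction on $j+k$, with $j\ge k$. The coefficient of $z^j\bar z^k$ on the left is $(L-(j-k)^2\lambda^2)\phi_{jk}$ plus known symmetric terms. When $j=k+1\ge2$ there is also the term $-2\lambda\Lambda_k\xi$.

If $j-k\notin\{1,N\}$, the operator is invertible on symmetric functions, because $(N-1)\lambda<1$ and $B'$ is antisymmetric. If $j-k=1$, we choose $\Lambda_k$ so that the equation is solvable. This gives $\phi_{j0}=a_j$ for $j<N$. Finally we put $\phi_{N0}=0$, which leaves the coefficient $-G_N$. ∎

We boost this approximate periodic solution:
$$u_p(t,x)=\phi\big[e^{i\Lambda\gamma(t-v(x-y))}z\big]\big(\gamma(x-y-vt)\big).$$
Let $\Phi_p$ be its Cauchy data at $t=0$. Let $r_p$ be the value at $t=0$ of $(\partial_t^2-\partial_x^2)u_p+F(u_p)$. A time translation of $u_p$ amounts to moving $p$ along the vector field $X(p)=(v,0,i\Lambda z/\gamma)$. Therefore
$$d\Phi_p\,X(p)=\mathcal F(\Phi_p)+(0,r_p). \tag{4.1}$$

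Fix $\kappa$ so small that $r_p$, and the derivatives of $\Phi_p$ and $r_p$ that occur below, are $O(e^{-2\kappa|x-y|})$ for $(v,z)$ near $(v_0,0)$. Then
$$r_p(x+y)=-2\operatorname{Re}\big(e^{-iN\lambda\gamma_0v_0x}z^N\big)G_N(\gamma_0x)+O\big((|z|+|v-v_0|)|z|^Ne^{-2\kappa|x|}\big). \tag{4.2}$$

Let $Z_j$ be the derivatives of $\Phi_p$ in the four real coordinates of $p$. At $p=(0,v_0,0)$ they span $\mathcal T$. Lemma 2.3 and the implicit function theorem give a $C^1$ curve $p(t)$ such that $U=\Phi_p+R(\cdot-y)$ with
$$\Omega(U-\Phi_p,Z_j)=0,\qquad |v-v_0|+|z|+\|R\|_{H^1\times L^2}\lesssim\delta . \tag{4.3}$$

Set $\eta=\dot p-X(p)$ and $\rho=|z|^N+\|f\|_{loc}$. We claim that
$$|\eta|\lesssim|z|^N+\delta\rho . \tag{4.4}$$
Differentiating (4.1) gives
$$dZ_j\,X+d\Phi_p\,\partial_jX=\mathcal F'(\Phi_p)Z_j+(0,\partial_jr_p).$$
Differentiate the orthogonality condition in (4.3) in time and insert this identity. The terms with $\mathcal F'(\Phi_p)$ cancel by skewness, and the term with $d\Phi_p\,\partial_jX$ vanishes by (4.3). What remains is
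$$\Omega(d\Phi_p\,\eta,Z_j)=O\big(|z|^N+\|f\|_{loc}^2+|z|^{N-1}\|f\|_{loc}+\delta|\eta|\big),$$
which proves (4.4).

From now on $\Phi_p$, $Z_j$ and $r_p$ are translated by $y$, so that they are centered at $0$. Let $\varphi$ be the first entry of $\Phi_p$. Put
$$\mathcal W=W(\varphi+f)-W(\varphi)-F(\varphi)\cdot f,\qquad \nabla\mathcal W=F(\varphi+f)-F(\varphi).$$
Then
$$f_t=g+\dot yf_x+S_1,\qquad g_t=f_{xx}+\dot yg_x-\nabla\mathcal W+S_2, \tag{4.5}$$
where
$$S=-(0,r_p)-d\Phi_p\,\eta,\qquad |S|+|S_x|\lesssim(|z|^N+\delta\rho)e^{-2\kappa|x|}. \tag{4.6}$$

Define $\mathfrak p=g\cdot f_x$, $\mathfrak e=\frac12(|g|^2+|f_x|^2)+\mathcal W$ and $\partial=\partial_t-\dot y\partial_x$. From (4.5) we get, in the sense of distributions,
$$\begin{aligned}\partial\mathfrak p&=(\mathfrak e-2\mathcal W)_x+\mathrm{Err},\qquad \partial\mathfrak e=\mathfrak p_x+\mathrm{Err},\\ \partial(f\cdot g)&=(f\cdot f_x)_x+|g|^2-|f_x|^2-f\cdot\nabla\mathcal W+\mathrm{Err}.\end{aligned} \tag{4.7}$$
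The errors come from $S$ and from the derivatives of $\varphi$ inside $\mathcal W$. With $\ell=\|e^{-\kappa|x|/2}(f_x,g)\|_{L^2_x}$, they satisfy
$$|\mathrm{Err}|\lesssim e^{-2\kappa|x|}\big(|f|^2+\rho\,|(f,f_x,g)|\big),\qquad \int(1+|x|)|\mathrm{Err}|\lesssim\rho(\rho+\ell). \tag{4.8}$$

The virial argument needs a velocity of bounded variation, which (4.4) does not provide. We use
$$c(t)=-\frac{\mathcal P(U)-\int\mathfrak p}{\mathcal E(U)-\int\mathfrak e}.$$

**Lemma 4.3.** *We have $|\dot c|\lesssim\rho(\rho+\ell)$, $|c-v|\lesssim|z|^N$ and $|c-\dot y|\lesssim\rho$.*

*Proof.* By (4.1) and (4.3),
$$\mathcal P(U)-\int\mathfrak p=\mathcal P(\Phi_p)+\Omega(\partial_x\Phi_p,R)=\mathcal P(\Phi_p),$$
$$\mathcal E(U)-\int\mathfrak e=\mathcal E(\Phi_p)+\Omega(\mathcal F(\Phi_p),R)=\mathcal E(\Phi_p)+\langle r_p,f\rangle .$$
So the denominator of $c$ is bounded below, and the first bound follows from (4.7) and (4.8). By (4.4), the other two reduce to $\mathcal P(\Phi_p)+v\mathcal E(\Phi_p)=O(|z|^N)$.

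Write $u$ for $u_p$ with $y=0$, and set
$$J^0=u_t\cdot u_x+v\big(\tfrac12|u_t|^2+\tfrac12|u_x|^2+W\big),\qquad J^1=\tfrac12|u_t|^2+\tfrac12|u_x|^2-W+vu_t\cdot u_x .$$
Then $\partial_tJ^0-\partial_xJ^1=(u_{tt}-u_{xx}+F(u))\cdot(u_x+vu_t)$. The integral of this over the region between the lines $t=0$ and $t=vx$ is $O(|z|^N)$.

On the first line, $J^0dx+J^1dt$ has integral $\mathcal P(\Phi_p)+v\mathcal E(\Phi_p)$. On the second line it equals
$$(u_t+vu_x)\cdot(u_x+vu_t)\,dx=\gamma^{-2}\Lambda\,(\partial_\vartheta\phi\cdot\phi_x)[z](\gamma x)\,dx .$$
The coefficient is odd in $x$, because $\phi[z]$ is symmetric. Stokes' theorem concludes. ∎

### §4.2 Nonlinear estimates

Let $A\ge4/\kappa$ be large, $\delta\le A^{-3}$ and $T>0$. Implicit constants do not depend on $A,\delta,T$. We write $\|\cdot\|$ for the norm of $L^2([0,T]\times\mathbb R)$ or of $L^2([0,T])$. Put
$$\zeta=e^{-|x|/A},\qquad D=f_x+cg,\qquad Y=\zeta D+(1-c^2)\zeta'f,\qquad \mathcal N=\|Y\|+\|\rho\|+\delta .$$

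**Lemma 4.4.** *For $A$ large enough,*
$$\mathcal N\lesssim\|\rho\|+A^{1/2}\delta, \tag{4.9}$$
$$\|\rho\|\lesssim\|z^N\|+A^{-1/2}\mathcal N+A^{1/2}\delta, \tag{4.10}$$
$$\|z^N\|^2\lesssim\delta^2+A^{-1/2}\mathcal N^2 . \tag{4.11}$$

We first list the quantities that $\mathcal N$ controls.

**Lemma 4.5.** *We have*
$$\|\ell\|+\|\zeta^2D\|+A^{-1}\|\zeta^2(f,f_x,g)\|\lesssim\mathcal N,\qquad \int_0^T|\dot c|\lesssim\mathcal N^2,\qquad \iint\zeta^2|f|^3\lesssim A^2\delta\mathcal N^2 .$$

*Proof.* Integrate the last identity of (4.7) against $e^{-\alpha|x|}$, with $0<\alpha\le\kappa$. Since
$$|g|^2-|f_x|^2=(1-c^2)|g|^2+2c\,g\cdot D-|D|^2,$$
Young's inequality gives, uniformly in $\alpha$,
$$\|e^{-\alpha|x|/2}(f_x,g)\|\lesssim\|e^{-\alpha|x|/2}(D,f)\|+\|\rho\|+\delta . \tag{4.12}$$
We also have $|D|\le\zeta^{-1}|Y|+A^{-1}|f|$. The choice $\alpha=\kappa$ gives $\|\ell\|\lesssim\mathcal N$, and Lemma 4.3 then gives the bound on $\dot c$.

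Let $w=\zeta f$ and $\mathcal D=(1-c^2)\partial_x+c\partial_t$. By (4.5),
$$\mathcal Dw=Y+\zeta e,\qquad e=c(\dot y-c)f_x+cS_1,\qquad \|e\|\lesssim\|\rho\| . \tag{4.13}$$
In particular $\|\mathcal Dw\|\lesssim\mathcal N$.

Let $k\in\{2,3\}$, and let $\chi$ be piecewise $C^1$ with $|\chi|\zeta^k\le1$. With $\chi'$ the distributional derivative,
$$\int\chi\,\mathcal D|w|^k=-(1-c^2)\int\chi'|w|^k+c\frac d{dt}\int\chi|w|^k . \tag{4.14}$$
Integrating by parts in $t$, the time integral of the last term is
$$O(\delta^k(1+\mathcal N^2))=O(\delta^{k-2}\mathcal N^2).$$
The same holds if that term is multiplied by $1-c^2$.

Take $k=2$ and $\chi=-\operatorname{sgn}(x)\zeta^2$, so that $\int\chi'|w|^2=2A^{-1}\int\zeta^2|w|^2-2|f(t,0)|^2$. We get
$$A^{-1}\|\zeta w\|^2\lesssim\|\zeta w\|\mathcal N+\mathcal N^2 .$$
Hence $\|\zeta^2f\|\lesssim A\mathcal N$ and $\|\zeta^2D\|\lesssim\mathcal N$. Now (4.12) with $\alpha=4/A$ bounds $\zeta^2(f_x,g)$.

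Finally take $k=3$ and $\chi=\operatorname{sgn}(x)\zeta^{-1}$, so that $\chi'\ge A^{-1}\zeta^{-1}$. For $M=\iint\zeta^2|f|^3$ we get
$$A^{-1}M\lesssim\iint\zeta^{-1}|w|^2|\mathcal Dw|+\delta\mathcal N^2\lesssim(\delta M)^{1/2}\mathcal N+\delta\mathcal N^2 .$$
This is the last bound. ∎

*Proof of (4.9).* Let $\psi=\int_0^x\zeta^2$, so that $|\psi|\le\min(|x|,A)$, and let
$$\mathcal I=\int\psi(\mathfrak p+c\mathfrak e)+\frac{1-c^2}2\int\psi'f\cdot g,\qquad|\mathcal I|\lesssim A\delta^2 .$$
We differentiate using (4.7), replace $\dot y$ by $c$, and use the identity
$$\mathfrak e-2\mathcal W+2c\mathfrak p+c^2\mathfrak e=|D|^2+(1-c^2)\big(\tfrac12|g|^2-\tfrac12|f_x|^2-\mathcal W\big).$$
The result is
$$\begin{aligned}\dot{\mathcal I}={}&-\int\zeta D\cdot Y+(1-c^2)\int\zeta^2\big(\mathcal W-\tfrac12f\cdot\nabla\mathcal W\big)\\&+O\big(\rho(\rho+\ell)+A\delta^2|\dot c|+\delta\rho\|\zeta^2(f,f_x,g)\|_{L^2_x}\big).\end{aligned}$$
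The last error bounds $|\dot y-c|\int\zeta^2|(f,f_x,g)|^2$.

We have $|\mathcal W-\frac12f\cdot\nabla\mathcal W|\lesssim|f|^3$ and
$$\zeta D\cdot Y=|Y|^2+(1-c^2)A^{-1}\operatorname{sgn}(x)\,w\cdot Y .$$
By (4.13), and by (4.14) with $\chi=\operatorname{sgn}x$ and $k=2$,
$$\Big|\iint(1-c^2)\operatorname{sgn}(x)\,w\cdot Y\Big|\lesssim\mathcal N^2+\|\zeta w\|\,\|e\|\lesssim\mathcal N^2+A\mathcal N\|\rho\| .$$
Integrating in time and using Lemma 4.5, we obtain
$$\|Y\|^2\lesssim A\delta^2+\|\rho\|\mathcal N+(A^{-1}+A^2\delta)\mathcal N^2 .$$
For large $A$ this gives (4.9). ∎

*Proof of (4.10).* Let now $\chi(x)=\chi_1(x/A)$, where $\chi_1$ is smooth, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put
$$\tilde R=(\chi f,\ \chi g-v_0\chi'f).$$
By (4.5),
$$\tilde R_t=\mathcal L\tilde R+\chi S+(K_1,K_2+\partial_xK_3), \tag{4.15}$$
where $K_1=(\dot y-v_0)\chi f_x$, $K_3=(\dot y-v_0)\chi g$ and
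$$\begin{aligned}K_2={}&-2\chi'(f_x+v_0g)-(1-v_0^2)\chi''f-v_0\chi'S_1\\&-(\dot y-v_0)\chi'(g+v_0f_x)-\chi\big(\nabla\mathcal W-F'(B(\gamma_0x))f\big).\end{aligned}$$
Here $|\dot y-v_0|+|c-v_0|\lesssim\delta$, the last bracket is $O(\delta|f|)$, and $\zeta\ge e^{-2}$ on the support of $\chi$. Lemma 4.5 gives $\|K_j\|\lesssim(A^{-1}+A\delta)\mathcal N$. By Cauchy–Schwarz in $x$,
$$\|K_j\|_{L^1_xL^2_t}+\|K_j\|_{L^2_tL^1_x}\lesssim A^{-1/2}\mathcal N . \tag{4.16}$$
By (4.3), $|\Pi\tilde R|\lesssim(\delta+e^{-\kappa A})(\rho+\ell)$. Also $\|(1-\chi)f\|_{loc}\lesssim e^{-\kappa A/4}\|\zeta^2f\|_{L^2_x}$ for large $A$. So (4.10) follows from Lemma 3.2, (4.6) and Lemma 4.5. ∎

*Proof of (4.11).* Let $\Theta=[\Psi]_{-N\lambda}$ and $\tau=N\lambda/\gamma_0$. Then $\Theta$ and its derivatives are bounded, and $\mathcal L\Theta=-i\tau\Theta$. Since $\mathcal L-i\tau$ is invertible on $\mathcal T$, we have $\Omega(Z,\Theta)=0$ for all $Z\in\mathcal T$. So (4.2), (4.4) and (4.6) give, for a constant $b$,
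$$\Omega(\chi S,\Theta)=-\gamma_0^{-1}\Gamma z^N+b\bar z^N+O\big((\delta+e^{-\kappa A})\rho\big).$$
Set $J=\Omega(\tilde R,\Theta)$. Then $|J|\lesssim A^{1/2}\delta$ and $\|J\|\lesssim A^{3/2}\mathcal N$. By (4.15) and (4.16),
$$\dot J=i\tau J-\gamma_0^{-1}\Gamma z^N+b\bar z^N+e_1,\qquad\|e_1\|\lesssim A^{-1/2}\mathcal N .$$
By (4.4), $\frac d{dt}z^N=i\tau z^N+O(\delta\rho)$. Therefore
$$\frac d{dt}\Big(\bar z^NJ+\frac b{2i\tau}\bar z^{2N}\Big)=-\gamma_0^{-1}\Gamma|z|^{2N}+O\big(\rho|e_1|+\delta\rho|J|+\delta\rho^2\big).$$
Integrate over $[0,T]$ and use $\Gamma\ne0$. ∎

*Proof of Theorem 4.1.* Lemma 4.4 gives $\mathcal N^2\lesssim A\delta^2+A^{-1/2}\mathcal N^2$. Fix $A$ large. Since $\mathcal N$ is finite, $\mathcal N\le C\delta$ uniformly in $T$. Hence $\rho$ and $\ell$ have norm $O(\delta)$ in $L^2(0,\infty)$, which is the integral bound.

Since $\dot z$ is bounded, $z\to0$. For a large constant $C_1$, the function $\int e^{-\kappa|x|}(\mathfrak e+C_1|f|^2)$ is comparable to $\|e^{-\kappa|x|/2}(f,f_x,g)\|_{L^2}^2$. It is integrable in time, and it is Lipschitz by (4.5) and (4.7). So it tends to $0$, and then $\rho\to0$ by Sobolev's inequality.

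Finally $\dot c\in L^1(0,\infty)$, so $c$ has a limit $v_+$. By Lemma 4.3, $v$ and $\dot y$ have the same limit, and $|v_+-v_0|\le C\delta$ by (4.3). ∎

## Appendix A. Proof of Proposition 2.1

Let $Q=P+4\theta^2=-\partial_x^2+4-6s^2$. We use the following classical facts about Pöschl–Teller operators.

- $P+1\ge0$, with kernel spanned by $s$, and $P\ge0$ on odd functions.
- $Q$ has the eigenvalues $0$ and $3$, with eigenfunctions $s^2$ and $s\theta$. The rest of its spectrum is $[4,\infty)$.

For $w=(\beta a,b)$, formula (2.1) gives
$$\beta^{-2}\langle(L-E)w,w\rangle=q_E(a,b)+4n^{-2}X_1+n^2X_2, \tag{A.1}$$
where $X_1=\langle(P+1-E)b,b\rangle$, $X_2=\|\theta a+sb\|_{L^2}^2$ and
$$q_E(a,b)=\langle(Q-E)a,a\rangle+8\langle\theta sa,b\rangle+\int b'^2+(1-E+2s^2)b^2 .$$
It suffices to consider real solutions of a definite parity.

**Step 1: there is at most one solution of each parity with $E\le1$.** The form $\mathfrak q(w)=\langle(L-1)w,w\rangle$ extends by continuity to the space where $w_1\in H^1$ and $w_2'\in L^2$. Solutions with $w'\in L^2$ and $E\le1$ lie in this space. They satisfy $\mathfrak q\le0$, and they are $\mathfrak q$-orthogonal for different $E$. So it is enough to show that $\mathfrak q$ is positive definite on a hyperplane of each parity class.

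For symmetric $w$, use $m^2=n^2+4$ to write
$$\mathfrak q(w)=\langle(Q-1)w_1,w_1\rangle+\langle(Q-4)w_2,w_2\rangle+\|n\theta w_1+msw_2\|_{L^2}^2 .$$
If $\langle w_2,s^2\rangle=0$, the second term is nonnegative. The first is at least $2\|w_1\|_{L^2}^2$. So the sum vanishes only for $w=0$.

For antisymmetric $w$, the function $b$ is odd, so $X_1\ge0$ at $E=1$. If $\langle a,s^2\rangle=0$, then $\langle(Q-1)a,a\rangle\ge3\|a\|_{L^2}^2$. Hence
$$\beta^{-2}\mathfrak q(w)\ge3\big\|a+\tfrac43\theta sb\big\|_{L^2}^2+\int b'^2+\big(2-\tfrac{16}3\theta^2\big)s^2b^2 .$$
The function $b_0=\theta+\frac35\theta^3$ is positive for $x>0$, where it satisfies
$$-b_0''+\big(2-\tfrac{16}3\theta^2\big)s^2b_0=\tfrac1{15}\theta s^2(6+46\theta^2-48\theta^4)>0 .$$
For odd $b$ we have $\int b'^2\ge-\int(b_0''/b_0)b^2$. Therefore $\mathfrak q(w)>0$ unless $w=0$.

**Step 2: the two eigenfunctions.** The antisymmetric one is $B'$. For the symmetric one, take $a=-s\theta$ and $b=\theta^2+n^{-2}s^2$ in (A.1), with $E=1$. Using $\int s^2=2$, $\int s^4=\frac43$ and $\int s^6=\frac{16}{15}$, we find
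$$\beta^{-2}\mathfrak q(w)=-\tfrac{16}{15}\big(n^{-2}+9n^{-4}+4n^{-6}\big)<0 .$$
So there is a symmetric eigenvalue below $1$. It is positive, because for symmetric $w\ne0$ in $H^1$
$$\langle Lw,w\rangle=\langle Pw_1,w_1\rangle+\langle(P+1)w_2,w_2\rangle+\|m\theta w_1+nsw_2\|_{L^2}^2>0 .$$
Here we used that $P$ has no null vector in $L^2$. Call this eigenvalue $\lambda^2$. It is simple and isolated, hence analytic in $m$. The test function $(0,s)$ gives $\lambda^2\le2n^2/3$.

**Step 3: monotonicity.** For odd $a$ we have $\langle Qa,a\rangle\ge3\|a\|_{L^2}^2$. Completing the square,
$$q_{1/3}(a,b)\ge\int\big(\tfrac23+2s^2-6\theta^2s^2\big)b^2=6\int\big(s^2-\tfrac13\big)^2b^2\ge0 .$$
Suppose $E=\lambda^2<1/3$ and $\xi=(\beta a,b)$. Then $q_E(a,b)>0$ while (A.1) vanishes, so $X_1<0$. By the Hellmann–Feynman formula, $d\lambda^2/d(n^2)$ has the sign of the derivative of (A.1) in $n^2$ at fixed $a,b,E$. This derivative is $X_2-4n^{-4}X_1>0$, which proves (b).

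**Step 4: there are no solutions with $E>1$.** If $E>m^2$, every nonzero solution oscillates at infinity, so $w'\notin L^2$. For $1<E\le m^2$ we use Frobenius series and Liouville's theorem, as in [Pe, KS, CDM].

Put $\nu=\sqrt{m^2-E}$. The solutions with $w'\in L^2(0,\infty)$ form a line, spanned by the one that behaves like $(s^\nu,0)$. So a global solution has one of the forms
$$w=\big(\theta s^\nu a(r),\,s^{\nu+1}b(r)\big)\ \text{ (symmetric)},\qquad w=\big(s^\nu a(r),\,\theta s^{\nu+1}b(r)\big)\ \text{ (antisymmetric)},$$
where $r=s^2$, the functions $a,b$ are analytic at $r=0$, and $a(0)=1$. Indeed, the recursion for their Taylor coefficients only divides by $\nu^2-(\nu+2j)^2$ with $j\ge1$, and by $1-E-(\nu+1+2j)^2$ with $j\ge0$. The coupling in (2.1) forces $b\not\equiv0$.

The system for $a,b$ has rational coefficients. Its only singular points are $r=0,1,\infty$, and they are regular. By parity, $a$ and $b$ are even analytic functions of $x$ near $0$, hence analytic at $r=1$. So they are entire and of polynomial growth. They are therefore polynomials.

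At $x=i\pi/2$, the potential in $L$ has leading term $(x-i\pi/2)^{-2}(2+h\,{}^th)$, with $h={}^t(m,-in)$. Since ${}^thh=4$, this matrix has the eigenvalues $2$ and $6$. The order $k>0$ of the singularity of $w$ must satisfy $k(k+1)\in\{2,6\}$. Thus $k\in\{1,2\}$, and two cases remain.

- In the symmetric case, $w=(\theta s^\nu,bs^{\nu+1})$ with $b$ constant and $\nu\in\{0,1\}$. The first equation gives $mnb=m^2-\nu(\nu+3)$, and the second gives $b=mn/(m^2+2\nu)$. For $\nu=0$ this means $n^2=m^2$. For $\nu=1$ it means $m^2=m^2+2$. Both are false.
- In the antisymmetric case, $\nu=0$ and $w=(1+as^2,b\theta s)$ with $a,b$ constant. The second equation gives $b=n/m$ and $a=-1$. The coefficient of $s^2$ in the first equation gives $a=-3/2$.

Neither case occurs, which proves (a). ∎

## Appendix B. Proof of Proposition 2.2

For $N\ge2$ let $I_N=\{m>2:(N-1)\lambda<1\}$. Then $I_2=(2,\infty)$. By Proposition 2.1(b), $\lambda\to0$ as $m\to2$, and $\lambda$ takes each value in $(0,\frac12]$ at most once. So each $I_N$ is an interval with left endpoint $2$.

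Let $H^k_\alpha$ be the space with norm $\|(\cosh x)^\alpha w\|_{H^k}$, and let $L^2_\alpha=H^0_\alpha$. All vector functions below are symmetric.

**Step 1: the coefficient extends to all of $I_N$.** Let $E<m^2$ and $\operatorname{Re}\sqrt{1-E}<\alpha<\sqrt{m^2-E}$. Consider operators from $H^2_{-\alpha}$ to $L^2_{-\alpha}$. The operator $-\partial_x^2+m^2-E$ is invertible. On even functions, $-\partial_x^2+1-E$ is onto and has a one-dimensional kernel. Since $V$ is a compact perturbation, $L-E$ is Fredholm of index $1$.

Its cokernel consists of the solutions of $Lw=Ew$ in $L^2_\alpha$. When there are none, its kernel is a line. This line is spanned by a real function $\Psi(m,E)$, which can be chosen locally analytic in the parameters. For $1<E<m^2$ this function has no growing part, so it is bounded.

Let $m\in I_N$ and $E=N^2\lambda^2$. Then $E<4<m^2$, and the cokernel is trivial by Proposition 2.1(a). Put $\mu=\sqrt{1-(N-1)^2\lambda^2}$. Locally in $m$, the functions $a_1,\dots,a_{N-1}$ are analytic with values in $H^2_b$, for any $0<b<\mu$. Each term of $G_N$ contains at least two of them, so $G_N$ is analytic with values in $L^2_{2b}$.

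Since $\operatorname{Re}\sqrt{1-E}<\mu$, we can choose $\alpha<2b$. Thus
$$\Gamma_N(m)=\langle G_N,\Psi(m,N^2\lambda^2)\rangle$$
is locally analytic on $I_N$. It is defined up to a nonvanishing factor, which comes from the normalizations of $\xi$ and $\Psi$. As $I_N$ is connected, either $\Gamma_N\equiv0$ or its zeros are isolated.

**Step 2: the functions $a_k$ as $m\to2$.** Let $\varepsilon=\beta^2$, so that $m^2=4/(1-\varepsilon)$. For small $\varepsilon$ we have $N\lambda<1$, so $a_N$ is defined. The recursion (2.2) says that $u=B+\sum_{k\le N}z^ka_k$ solves
$$-\lambda^2(z\partial_z)^2u-u_{xx}+F(u)=0\pmod{z^{N+1}}.$$

We seek a solution with $\lambda^2=\varepsilon e$ and
$$u=(\theta+\varepsilon p,\ \beta q),\qquad q=Ys+\varepsilon\tilde q,\qquad Y=1+2z+\sum_{k=2}^Ny_kz^k .$$
The unknowns $e$ and $y_k$ are real numbers. The unknowns $p$ and $\tilde q$ are polynomials in $z$ of degree at most $N$, with no constant term and with coefficients in $H^2_{3/4}$. The coefficients of $p$ are odd. Those of $\tilde q$ are even and orthogonal to $s$.

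We have
$$\frac{m^2}2(|u|^2-1)=-2s^2+\varepsilon r,\qquad r=\frac2{1-\varepsilon}\big(2\theta p+\varepsilon p^2+q^2-s^2\big).$$
The equations become, modulo $z^{N+1}$,
$$\begin{aligned}Pp-\varepsilon e(z\partial_z)^2p+r(\theta+\varepsilon p)&=0,\\ (P+1)\tilde q-e(z\partial_z)^2q+rq&=0 .\end{aligned} \tag{B.1}$$

At $\varepsilon=0$ the first equation is $Qp=-2\theta s^2(Y^2-1)$. Since $Q$ is invertible on odd functions and $Q(xs^2)=4\theta s^2$,
$$p=-\tfrac12xs^2(Y^2-1),\qquad r=2s^2(1-x\theta)(Y^2-1).$$
The second equation determines $\tilde q$, provided that its pairing with $s$ vanishes. As $\int s^4(1-x\theta)=1$, this condition is the Duffing equation
$$e(z\partial_z)^2Y=Y(Y^2-1). \tag{B.2}$$
It is solved by $e=2$ and $Y=(1+z)/(1-z)$, because this function satisfies $z\partial_zY=\frac12(Y^2-1)$. So $y_k=2$ for every $k$.

The coefficient of $z$ in (B.2) is $2e-4$. For $k\ge2$, the coefficient of $z^k$ is $(ek^2-2)y_k$ plus terms in the $y_j$ with $j<k$. So the Jacobian in $(e,y_2,\dots,y_N)$ is triangular and invertible. The operators $Q$ and $P+1$ are invertible on the relevant subspaces also with the weight $3/4$. The implicit function theorem therefore solves (B.1) smoothly for small $\varepsilon$.

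The coefficient of $z$ in this solution is a symmetric eigenfunction of $L$. By Proposition 2.1, its eigenvalue $\varepsilon e$ is $\lambda^2$, and we may take it as $\xi$. The other coefficients are then the $a_k$. We conclude that
$$\lambda^2=2\beta^2+O(\beta^4),\qquad a_k=2\beta\,(0,s)+O(\beta^2)\ \text{ in }H^2_{3/4},\quad 1\le k\le N . \tag{B.3}$$
Moreover, $-G_N$ is the coefficient of $z^N$ in $\varepsilon ru$, computed with $a_N$ omitted. Hence $G_N=O(\beta^2)$ in $L^2_{3/2}$.

**Step 3: the coefficient as $m\to2$.** The operator $L$ is analytic in $\beta$ near $0$, where it equals $\operatorname{diag}(Q,P+1)$. At $\beta=E=0$, the symmetric $L^2$ solutions are the multiples of $(0,s)$, which is not in $L^2_{3/2}$. So the construction of Step 1 applies with $\alpha=3/2$. It gives $\Psi\in H^2_{-3/2}$, analytic in $(\beta,E)$ near $(0,0)$ and equal to $(0,s)$ there.

By uniqueness, $\Psi(m,\lambda^2)$ is a multiple of $\xi$, and it tends to $(0,s)$ in $L^2$ by (B.3). Also $\Psi(m,N^2\lambda^2)=\Psi(m,\lambda^2)+O(\beta^2)$ in $L^2_{-3/2}$. Since $G_N=(L-N^2\lambda^2)a_N$, we obtain
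$$\Gamma_N=(1-N^2)\lambda^2\langle a_N,\Psi(m,\lambda^2)\rangle+O(\beta^4)=8(1-N^2)\beta^3+o(\beta^3).$$
Thus $\Gamma_N\not\equiv0$, and its zeros are isolated in $I_N$.

Let $\Sigma$ be the set of $\sigma$ such that, for some $N\ge2$, either $N\lambda=1$, or $(N-1)\lambda<1<N\lambda$ and $\Gamma_N=0$. It is countable by the above. Its complement is the set where $(N-1)\lambda<1<N\lambda$ and $\Gamma_N\ne0$ for some $N$, and this set is open. ∎
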